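\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{constr}[thm]{Construction}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Arg}{Arg}
\DeclareMathOperator{\Crit}{Crit}

\begin{document}
\title{Smooth Lagrangian $T^3$-fibrations of type $(2,1)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct $C^\infty$ Lagrangian $3$-torus fibrations with the topology of the $(2,1)$ fibre, or negative vertex, of Gross' topological mirror symmetry. This is the case left open in Casta\~no Bernard's work on the other two singular fibres. The examples carry infinitely many symplectic invariants. Their regularity is optimal, since no real analytic example exists. As an application we obtain $C^\infty$ Lagrangian fibrations with trivalent discriminant on compact symplectic $6$-manifolds, including manifolds homeomorphic to the quintic and to its mirror.
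\end{abstract}

\section{Introduction}

Strominger, Yau and Zaslow \cite{SYZ} predicted that mirror Calabi--Yau threefolds are fibred by dual special Lagrangian tori. Gross \cite{TMS} established the topological content of this prediction for the quintic. The discriminant of his fibration is a trivalent graph. There are three kinds of singular fibre, labelled by their first two Betti numbers:
\begin{itemize}
\item \emph{type $(2,2)$}, over the edges, is the product of a pinched torus and a circle;
\item \emph{type $(1,2)$}, over the positive vertices, is a $3$-torus with a $2$-torus collapsed to a point;
\item \emph{type $(2,1)$}, over the negative vertices, is $T^2\times S^1$ with the circles over a figure eight collapsed to points.
\end{itemize}
Duality exchanges the last two types, so a symplectic version of the picture needs both.

Casta\~no Bernard \cite{CB} studied the families $\mathcal L(2,2)$, $\mathcal L(1,2)$ and $\mathcal L(2,1)$ of $C^\infty$ Lagrangian fibrations with these fibres. In each of the first two he constructed a fibration $\mathcal F_H$ for every smooth function $H$ on the base, and he related its symplectic class to the Taylor series of $H$ along the discriminant. Whether $\mathcal L(2,1)$ has any element was left open.

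The models found for the negative vertex have all given up smoothness. Ruan \cite{Ruan} has a piecewise smooth fibration of the quintic with a graph as discriminant, and raises the question of how smooth such a fibration can be. The model of Casta\~no Bernard and Matessi \cite{CBM} is piecewise smooth, and its discriminant is thickened to codimension one near the vertex. This is the behaviour that Joyce \cite{Joyce} expects of generic special Lagrangian fibrations. Evans and Mauri \cite{EM} obtain a Y-shaped discriminant with a continuous map, which is a smooth submersion over the complement of the discriminant. To our knowledge the $C^\infty$ problem has remained open. We solve it here.

\subsection{Statement of the main results}

Gross' model is recalled in Construction \ref{gross}. Its singular set is a pair of pants $\Sigma$, which meets the central fibre in a figure eight $K$. The model is only topological, so we compare fibrations with it by homeomorphisms, as in \cite{CBM}.

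\begin{defi}
The family $\mathcal L(2,1)$ consists of the $C^\infty$ Lagrangian fibrations $f:(X,\omega)\to B\subset\R^3$ that are conjugate to Gross' model by homeomorphisms taking $\Crit f$ onto $\Sigma$. We put the vertex of the discriminant $\Delta$ at $0$.
\end{defi}

\begin{thm}\label{exist}
There is a fibration $\mathcal F=(X,\omega,f)$ in $\mathcal L(2,1)$. It has a Lagrangian section, and $f_3$ generates a circle action with fixed set $\Sigma$. The points of $\Sigma\setminus K$ are non-degenerate of rank one and focus-focus type. The components $f_1,f_2$ vanish to infinite order along $K$.
\end{thm}

The next result extends the existence theorem of \cite{CB} to the third family. An equivalence is called \emph{marked} if it matches corresponding periods; see \S\ref{sec inv}.

\begin{thm}\label{invariants}
For each $H\in C^\infty(B)$ there is a germ $\mathcal F_H\in\mathcal L(2,1)$ whose periods are those of $\mathcal F$, with $dH$ added to one of them. There is a leg $\Delta_1$ of $\Delta$ with the following property. If $\mathcal F_H$ and $\mathcal F_{H'}$ are related by a marked equivalence, then near $0$ the function $H-H'$ is constant to infinite order along $\Delta_1$.
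\end{thm}

The degeneracy in Theorem \ref{exist} cannot be removed.

\begin{thm}\label{sharp}
No element of $\mathcal L(2,1)$ is real analytic. For every element of $\mathcal L(2,1)$, at least one of the two loops of $K$ consists entirely of degenerate critical points.
\end{thm}

Finally, we remove both the thickening and the loss of smoothness from the main theorem of \cite{CBM}, whose terminology we use.

\begin{thm}\label{compact}
Let $(B,\Delta)$ be a compact simple integral affine $3$-manifold with singularities whose negative vertices are straight. After bending $\Delta$ near each negative vertex, within the plane containing it, the bundle $T^*(B\setminus\Delta)/\Lambda$ compactifies to a closed symplectic manifold $X$ with a $C^\infty$ Lagrangian fibration $X\to B$. Its discriminant is the trivalent graph $\Delta$, and its singular fibres are of types $(2,2)$, $(1,2)$ and $(2,1)$.
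\end{thm}

Topologically, $X$ is one of Gross' semi-stable compactifications. For the two examples treated in \cite{CBM} it is therefore, by \cite{TMS}, homeomorphic to the quintic and to its mirror respectively. We do not prove that the symplectic form is a K\"ahler form of the quintic, and we claim nothing about special Lagrangian fibres. Also, Theorem \ref{invariants} gives invariants of $\mathcal L(2,1)$, not a complete classification.

Theorem \ref{exist} is proved in three stages. We first build a Lagrangian fibration on a conic bundle which is singular only along $K$. We then show that its total space is a smooth symplectic manifold along $K$ as well. Last, we move the fibres near the regular part of the central fibre, so that the map can be flattened along $K$ without acquiring new critical points. The conic bundles are modelled on those of \cite{Gex,AAK}, and symplectic parallel transport was used for related purposes in \cite{Ruan}. Flat first integrals are a known way around analytic obstructions to integrability; see \cite{BT}.

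\section{Preliminaries}

A \emph{Lagrangian fibration} is a proper $C^\infty$ map $f:(X^6,\omega)\to B^3$ whose regular points are dense and whose fibres are connected, and Lagrangian at regular points. The Hamiltonian flows of functions on $B$ define an action of $T^*_bB$ on $f^{-1}(b)$. This action is transitive on each component of the regular part of the fibre. The stabilisers form the \emph{period lattice} $\Lambda$, which is locally spanned by differentials of action functions. Over the regular values, a Lagrangian section identifies $X$ with $T^*B/\Lambda$ \cite{Dui}. An \emph{equivalence} is a symplectomorphism covering a diffeomorphism of the bases.

We shall use the following facts about the edges. They rest on the normal form of \cite{MZ}.

\begin{thm}[\cite{CB,VN}]\label{edge}
Consider a Lagrangian fibration near a fibre of type $(2,2)$ whose critical circle is non-degenerate of rank one and focus-focus type.
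\begin{itemize}
\item[(i)] The normal form gives coordinates $(s,r)$ on the base, $s=s_1+is_2$, in which $\Delta=\{s=0\}$ and the actions are $2\pi s_2$, $r$ and $\mathcal A=\mathcal A_0(s)+H(s,r)$. Here $H$ is smooth, $\mathcal A_0(0)=0$ and $d\mathcal A_0=-\log|s|\,ds_1+\Arg s\,ds_2$.
\item[(ii)] Every smooth $H$ defined near a segment of the $r$-axis arises from a fibration with a Lagrangian section. Two fibrations with the same $H$ are equivalent over the identity, by a map matching any given Lagrangian sections.
\item[(iii)] If an equivalence matches the three actions of two such fibrations, then their functions $H$ agree to infinite order along $\Delta$.
\end{itemize}
\end{thm}

Part (iii) is V\~u Ng\d{o}c's theorem, applied to the reduced space at each value of $r$.

\begin{constr}[Gross \cite{TMS}]\label{gross}
Let $B$ be a $3$-ball and $\Delta\subset B$ a cone over three points. Let $\Sigma\subset T^2\times B$ be a pair of pants lying over $\Delta$. Over the three legs it meets the tori in circles of classes $(1,0)$, $(0,1)$ and $(-1,-1)$. Over the vertex it meets the torus in a figure eight $K$, whose complement is an open square. Take the circle bundle on $(T^2\times B)\setminus\Sigma$ whose Chern class is $\pm1$ on the spheres linking $\Sigma$ and zero on the tori. Add a copy of $\Sigma$, over which the circles collapse. The model is the resulting map to $B$.
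\end{constr}

\section{The family $\mathcal L(2,1)$}

\subsection{The critical surface}

Let $T^2=\R^2/\Z^2$, let $D\subset\R^2$ be a small disc about $0$, and give $Y=T^2\times D$ the form $\omega_Y=dq_1\wedge dp_1+dq_2\wedge dp_2$. All choices are understood to be made over a slightly larger disc. We write $y=(q,p)$ and $o=(0,0)$, and $|y|$ is the distance to $o$. Put
\[
\tau=p_1+p_2,\quad \eta=p_2-p_1,\quad \sigma=\tfrac12(q_1+q_2),\quad \xi=\tfrac12(q_2-q_1),
\]
so that $\omega_Y=d\sigma\wedge d\tau+d\xi\wedge d\eta$. With $\kappa(\tau)=e^{-1/\tau^2}$, define three arcs in $D$:
\[
\Delta_1=\{\tau>0,\ \eta=-\kappa\},\quad \Delta_2=\{\tau>0,\ \eta=\kappa\},\quad \Delta_3=\{\tau<0,\ \eta=0\}.
\]
Let $C_1=\{q_2=0\}$ and $C_2=\{q_1=0\}$. Let $C_3=C_3(\tau)$ be the circle obtained from $C_1\cup C_2$ by replacing it near $q=0$ with $q_1q_2+\kappa(\tau)^2\beta(q)=0$. Here $\beta$ is a cut-off function equal to $1$ near $0$. This circle has class $\pm(1,1)$. Set
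\[
K=(C_1\cup C_2)\times\{0\},\quad U=(T^2\times\{0\})\setminus K,\quad
\Sigma=K\cup\bigcup_j\{p\in\Delta_j,\ q\in C_j\}.
\]
Since $\kappa$ is flat at $0$, the set $\Sigma\setminus o$ is locally a smooth graph over the $(\sigma,\tau)$-plane. On it $\omega_Y$ equals $(1+\kappa')d\sigma\wedge d\tau$ for $\tau\ge0$, and $d\sigma\wedge d\tau$ for $\tau\le 0$. Thus $\Sigma\setminus o$ is a symplectic surface. The singularity at $o$ can be straightened.

\begin{lem}\label{straighten}
There is a Hamiltonian $h_s$, smooth on $[0,1]\times(Y\setminus o)$ and supported near $o$, with $|h_s|\le C|y|^2$ and $|dh_s|\le C|y|$, whose time one map extends to a homeomorphism $g$ of $Y$ such that $g(\Sigma)$ is a smooth symplectic surface.
\end{lem}

\begin{proof}
Write $Z=\xi+i\eta$ and $\sigma+i\tau=re^{i\vartheta}$. Near $o$, $\Sigma$ is the graph of the two-valued function
\[
Z=\pm(\sigma+iE)\quad(\tau\ge0),\qquad Z=\pm\sqrt{\sigma^2+E^2}\quad(\tau\le0),
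\]
with $E=\kappa(\tau)$. We deform its germ in three steps.

First replace $E$ by $(1-s)\kappa(\tau)+sr\kappa(\tau/r)$. Away from the origin these functions are smooth, flat along $\tau=0$ and positive elsewhere. They have bounded gradient and increase with $\tau$ for $\tau\ge0$. Hence $Z$ is non-zero off the origin, has bounded derivative and non-negative Jacobian, and satisfies $|\partial_sZ|\le Cr$. At $s=1$ we have $Z=re^{l(\vartheta)+i\varphi(\vartheta)}$, with $\varphi'\ge0$ and $\varphi(\vartheta+2\pi)=\varphi(\vartheta)+\pi$.

Next move $(l,\varphi)$ linearly to $(0,\vartheta/2)$. The Jacobian $e^{2l}\varphi'$ stays non-negative. The surface is now $\sigma+i\tau=Z^2/|Z|$, a graph over the $Z$-plane with positive Jacobian. Finally, multiply the right hand side by a factor decreasing from $1$ to $0$.

We obtain an isotopy $\Sigma_s$ of surfaces in a punctured ball, ending at a symplectic plane, with velocity $O(|y|)$. Each $\Sigma_s$ is locally a graph of bounded slope and non-negative Jacobian, so $\omega_Y$ is uniformly non-degenerate on its tangent planes. The $\omega_Y$-normal component of the velocity is therefore $O(|y|)$ too.

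Near $\Sigma_s$ choose a function, depending smoothly on $s$, which vanishes on $\Sigma_s$ and has this component as its Hamiltonian field along $\Sigma_s$. Cut it off in a tube about $\Sigma_s$ whose width is a sufficiently small positive function with bounded gradient. Because the function vanishes on $\Sigma_s$, the result satisfies the stated bounds. Cut it off again outside a small ball. The flow changes $|y|$ by a bounded factor, so it is complete on $Y\setminus o$ and extends continuously to $o$. Near $o$ it takes $\Sigma$ to the plane.
\end{proof}

In particular $\Sigma$ is an oriented topological surface with three ends which retracts onto $K$. So it is a pair of pants.

\subsection{Conic bundles}

Let $T\subset Y$ be a neighbourhood of $K$. By \emph{data} on $T$ we mean a pair $(F,\alpha)$, where $\alpha$ is a real $1$-form on $T\setminus K$ and $F=u+iv$ is a smooth function on $T\setminus K$. We require $F$ to have zero set $\Sigma\setminus K$ and to be \emph{positive}: along $\Sigma\setminus K$ the form $\omega_Y\wedge du\wedge dv$ is a positive multiple of $\omega_Y^2$. Write $\theta=\arg F$.

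\begin{lem}\label{adapted}
There are data $(F,\alpha)$ on $Y$ and an open set $W$, with $U\subset W\subset Y\setminus\Sigma$, such that $F=1$ and $\alpha=0$ on $W$, and such that on each torus $p=\mathrm{const}$, away from $\Sigma$,
\begin{equation}\label{lagr}
d\alpha=0,\qquad d|F|\wedge(d\theta-\alpha)=0 .
\end{equation}
\end{lem}

\begin{proof}
Choose disjoint neighbourhoods $B_j\subset D\setminus\{\tau=0\}$ of the arcs $\Delta_j$. Let $\eta_j$ be $\pm(\eta+\kappa)$, $\pm(\eta-\kappa)$, $\pm\eta$ for $j=1,2,3$. Choose $\phi_j:T^2\times B_j\to\R/\Z$ which vanishes at distance more than $|\tau|$ from $C_j$, and takes the value $\frac12$ exactly on $C_j$, transversally. Put
\[
F_j=\frac{1+e^{\eta_j+2\pi i\phi_j}}{1+e^{\eta_j}} .
\]
This function cuts out $\Sigma$ over $B_j$, and we fix the sign of $\eta_j$ so that it is positive. It equals $1$ near $U$. On each torus it depends only on $\phi_j$, so $d|F_j|\wedge d\arg F_j=0$ there.

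The $F_j$, together with the function $1$ on $Y\setminus\Sigma$, describe a section of a line bundle on $Y\setminus K$. Its Chern class is the restriction of the class in $H^2(Y,\Z)$ dual to $\Sigma$. That class vanishes, since $Y$ retracts onto a torus missing $\Sigma$. Hence there is a function $F$ on $Y\setminus K$, non-zero off $\Sigma$, with each $F/F_j$ smooth and nowhere zero. As $U$ is contractible and closed in $Y\setminus K$, we may arrange that $F=1$ near $U$.

Take functions $\chi_j$ on $D\setminus 0$, supported in $B_j$ and equal to $1$ near $\Delta_j$. Multiplying $F$ by a positive function equal to $1$ near $U$, we arrange that $|F|=|F_j|$ over the support of $\chi_j$. Define
\[
\alpha=d\theta-\sum_j\chi_j\,d\arg F_j .
\]
Near $\Sigma\setminus K$ this is the smooth form $d\arg(F/F_j)$, and near $U$ it is zero. The $\chi_j$ are constant on each torus, so (\ref{lagr}) holds.
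\end{proof}

Fix this $W$. Let $\delta=(|p|^2+\delta_1)^{1/2}$, where $\delta_1\ge0$ is smooth on $Y$ with zero set $Y\setminus W$. Then $\delta$ vanishes exactly on $K$, and $\delta\le C|y|$ near $o$. At points outside $W\cup K$ we have $\delta=|p|$ and $d\delta=d|p|$. Let $\chi:\R\to[0,1]$ be $1$ near $0$ and supported in $(-1,1)$. For a positive function $\lambda$, to be chosen, put
\[
\varepsilon(y,t)=\lambda(\delta(y))\,\chi\big(t/\delta(y)\big).
\]
This function extends by zero to a smooth function off $K\times\{0\}$.

A quantity is $O(\lambda)$ if it is bounded by $C(y)\,(\lambda+|\lambda'|)(\delta(y))$, where $C$ is locally bounded off $K$ and independent of $\lambda$ and $t$. For example, $\varepsilon$ and its derivative in $y$ are $O(\lambda)$. The sets $\{\delta\ge c\}$, $c>0$, stay away from $K$. So we can choose $\lambda$ to make finitely many such quantities smaller than any prescribed positive continuous function on $\overline Y\setminus K$. This is what ``$\lambda$ small'' will mean.

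On $\C^2$ with its standard form put $\mu=\frac12(|z_1|^2-|z_2|^2)$ and $\rho=\frac12(|z_1|^2+|z_2|^2)$. Given data on $T$, define
\[
X(F,\alpha)=\{(y,z)\in T\times\C^2 : z_1z_2=\varepsilon(y,\mu)F(y)\},
\]
\[
\omega=\omega_Y+\omega_{\C^2}+\tfrac12d\big((\rho_0-\rho)\alpha\big),\qquad \rho_0=\sqrt{\mu^2+\varepsilon^2}.
\]
We take $\lambda$ small enough that $\varepsilon F$ extends continuously by zero over $K$. We identify $\Sigma$ and $K$ with their copies in $\{z=0\}$. Where $|\mu|>\delta$ the equation is $z_1z_2=0$ and $\rho_0=\rho$. Hence $X(F,\alpha)\setminus K$ is a smooth manifold and $\omega$ is a smooth closed form on it.

The circle acts by $(e^{i\psi}z_1,e^{-i\psi}z_2)$, with moment map $\mu$ and fixed set $\Sigma$. The quotient map is $(y,\mu):X(F,\alpha)\to T\times\R$. On the level $\mu=t$ we have $\rho^2=t^2+\varepsilon^2|F|^2$, and the reduced form is
\begin{equation}\label{reduced}
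\omega_t=\omega_Y+\frac{d(\varepsilon u)\wedge d(\varepsilon v)}{2\rho}+\tfrac12d\big((\rho_0-\rho)\alpha\big).
\end{equation}
Off $\Sigma$ the middle term equals $\frac12d\rho\wedge d\theta$.

\begin{lem}\label{transport}
Let $(F_s,\alpha_s)$, $s\in[0,1]$, be a smooth family of data defined on a neighbourhood of $\overline T$. For $\lambda$ small, $\omega$ is symplectic on every $X(F_s,\alpha_s)\setminus K$. Moreover, there is a homeomorphism between neighbourhoods of $K$ in $X(F_0,\alpha_0)$ and $X(F_1,\alpha_1)$ which fixes $K$, preserves $\mu$, and is a symplectomorphism off $K$.
\end{lem}

\begin{proof}
At a point with $z=0$ the tangent space is $T\Sigma\oplus\C^2$, and $\omega=\omega_Y|_\Sigma+\omega_{\C^2}+O(\lambda)$. Elsewhere it suffices to show that $\omega_t$ is non-degenerate. We have
\[
\rho\ge\varepsilon|F|,\quad |d\rho|\le|d(\varepsilon F)|,\quad |d\rho_0|\le|d\varepsilon|,\quad |\rho_0-\rho|\le\varepsilon(1+|F|).
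\]
Expanding (\ref{reduced}) therefore gives
\[
\omega_t=\omega_Y+\frac{\varepsilon^2}{2\rho}\,du\wedge dv+O(\lambda).
\]
Outside a fixed neighbourhood of $\Sigma\setminus K$ the second term is $O(\lambda)$. Inside a thin enough one, $\ker dF$ is symplectic. By positivity, the second term then only multiplies $\omega_Y$ on the symplectic complement of $\ker dF$ by a factor $\ge1$. So for $\lambda$ small $\omega_t$ is non-degenerate. Its inverse is bounded locally on $T\setminus K$, uniformly in $t$, $s$ and $\lambda$.

The formula for $\omega$ defines a closed invariant form on the total space of the family. Let $\partial_s+V$ be the lift of $\partial_s$ which is orthogonal to the members of the family. It is smooth off $K$ and preserves $\mu$, and its flow preserves their symplectic forms. On the level $\mu=t$, its component along $Y$ is $\omega_t$-dual, up to sign, to
\[
\frac{\varepsilon\dot u\,d(\varepsilon v)-\varepsilon\dot v\,d(\varepsilon u)}{2\rho}+\tfrac12\big((\rho_0-\rho)\dot\alpha-\dot\rho\,\alpha\big),
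\]
where a dot denotes $\partial_s$. Since $\dot F$ vanishes on $\Sigma$, we have $|\dot F|\le C(y)|F|$, and this form is $O(\lambda)$.

Choose $\lambda$ so that the $Y$-component of $V$ has length at most $\operatorname{dist}(y,K)$. Note also that $V=0$ where $|\mu|>\delta$. Trajectories starting near $K$ then exist for $s\in[0,1]$, and they move $y$ by $O(\operatorname{dist}(y,K))$. The same holds backwards in time. So the time one map and its inverse extend continuously by the identity on $K$.
\end{proof}

From now on $(F,\alpha)$ is the pair of Lemma \ref{adapted}, $X=X(F,\alpha)$, and $f_0=(p,\mu):X\to D\times\R$.

\begin{prop}\label{rough}
The map $f_0$ is an instance of Construction \ref{gross}. On $X\setminus K$ it is smooth with Lagrangian fibres. Its critical set there is $\Sigma\setminus K$, which is non-degenerate of rank one and focus-focus type. Over $W$ we have $X=W\times\R\times S^1$ and $\omega=\omega_Y+dt\wedge d\psi$.
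\end{prop}

\begin{proof}
The quotient map is proper and is a circle bundle off $\Sigma\times\{0\}$. It is the Hopf fibration on linking spheres, and $\arg z_1$ trivialises it over $t>0$. This proves the first claim, and shows that $f_0$ is a submersion where $z\ne0$.

On a torus $p=\mathrm{const}$, away from $\Sigma$,
\[
2\omega_t=d\rho\wedge(d\theta-\alpha)+d\rho_0\wedge\alpha+(\rho_0-\rho)d\alpha .
\]
This vanishes on $W$, where $d\theta=\alpha=0$. At other points $d\varepsilon$ vanishes along the torus, so $d\rho_0=0$ and $d\rho$ is a multiple of $d|F|$. The form then vanishes by (\ref{lagr}). By continuity the fibres are Lagrangian at all regular points.

Near a point of $\Sigma$ over $\Delta_j$, the manifold $X$ is parametrised by $\Sigma\times\C^2$, and $F_j=\gamma z_1z_2$ with $\gamma\ne0$. Use $(\tau,\eta_j,t)$ as coordinates on the base. The function $\tau$ is a submersion on $\Sigma$, and $\eta_j=-2\re F_j+O(|F_j|^2)$. The normal Hessians of $\eta_j$ and $\mu$ are thus $-2\re(\gamma z_1z_2)$ and $\mu$, which form a focus-focus pair.

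Over $W$ the product $z_1z_2$ is real and non-negative. We take $\psi=\arg z_1$ or $\psi=-\arg z_2$, whichever is defined.
\end{proof}

\subsection{The symplectic structure along $K$}

\begin{prop}\label{fill}
For $\lambda$ small, the symplectic structure of $X\setminus K$ extends to a smooth symplectic structure on the topological space $X$, for which $\mu$ is smooth.
\end{prop}

\begin{proof}
Let $\Sigma'$ be a neighbourhood of $K'=g(K)$ in the smooth surface $g(\Sigma)$. Its normal bundle is trivial. By the symplectic neighbourhood theorem, each framing gives a tube $T'=\Sigma'\times\{|\zeta|<r_0\}$ carrying the product form. Put $T=g^{-1}(T')$. Then $\zeta\circ g$ is a positive defining function on $T\setminus K$. We identify a neighbourhood of $K$ in $X$ with a neighbourhood of $K'$ in $\Sigma'\times\C^2$, in three steps.

\emph{Step 1: changing the data.} In this step we write $\zeta$ for $\zeta\circ g$. The winding number of $F/\zeta$ vanishes on a meridian of $\Sigma$, so it defines a class in $H^1(\Sigma',\Z)$. We choose the framing so that this class is zero.

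Near $\Sigma\setminus K$ write $F=F'\zeta+F''\bar\zeta$ with $F',F''$ smooth. Positivity gives $|F'|>|F''|$ near $\Sigma\setminus K$. Let $\chi'$ be a cut-off function supported in that region and equal to $1$ near $\Sigma\setminus K$. The functions $F-s\chi'F''\bar\zeta$ are positive defining functions. At $s=1$ we reach $\zeta$ times a smooth nowhere vanishing function on $T\setminus K$. This factor has a logarithm, by our choice of framing, so we can deform it to $1$. We also scale $\alpha$ to zero. None of this depends on $\lambda$. After shrinking $T$, Lemma \ref{transport} allows us to replace $X$ near $K$ by $X(\zeta\circ g,0)$.

\emph{Step 2: straightening.} Put $\varepsilon'(y,t)=\varepsilon(g^{-1}(y),t)$ and
\[
X'=\{z_1z_2=\varepsilon'\zeta\}\subset T'\times\C^2 .
\]
For a small constant $c>0$ consider the Hamiltonian
\[
h_s(y)\Big(1-\chi\big(|y|/(c|\mu|)\big)\Big)
\]
on $Y\times\C^2$. It is smooth away from $\{y=o,\ \mu=0\}$. Its flow preserves $\mu$ and $z_1z_2$, and changes $|y|$ by at most a factor $C_1$ independent of $c$.

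Where $|y|\ge C_1c|\mu|$, the time one map is $(y,z)\mapsto(g(y),z)$. On each level of $\mu$ it therefore maps the ball $|y|<C_1c|\mu|$ onto the image of that ball under $g$. For $c$ small we have $\delta<|\mu|$ on this ball, so the equations of both hypersurfaces reduce to $z_1z_2=0$ there. Thus the time one map takes $X(\zeta\circ g,0)$ to $X'$. It is a symplectomorphism off $K$, and it extends to a homeomorphism taking $K$ to $K'$.

\emph{Step 3: the chart.} For $(w,\zeta,z)\in X'$ define $z'\in\C^2$ by
\[
|z_j'|^2=|z_j|^2+|\zeta|^2,\qquad \arg(z_1'z_2')=\arg\zeta,\qquad \arg z_j'=\arg z_j\ \text{ if } z_j\neq0 .
\]
Where $z_1\neq0$ this reads
\[
z_1'=z_1\sqrt{1+|\zeta|^2/|z_1|^2},\qquad z_2'=\zeta z_1^{-1}\sqrt{|z_1|^2+\varepsilon'^2},
\]
and symmetrically where $z_2\ne0$. Where $\varepsilon'>0$ it reads
\[
z_1'=z_1\sqrt{1+|z_2|^2/\varepsilon'^2},\qquad z_2'=z_2\sqrt{1+|z_1|^2/\varepsilon'^2}.
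\]
So $\Psi(w,\zeta,z)=(w,z')$ is continuous, equivariant, and smooth off $K'$. It preserves $\mu$. From
\[
\sum_j|z_j'|^2d\arg z_j'=\sum_j|z_j|^2d\arg z_j+|\zeta|^2d\arg\zeta
\]
we see that $\Psi$ pulls back the product form of $\Sigma'\times\C^2$ to $\omega$. It is therefore a local symplectomorphism off $K'$.

It remains to check injectivity. The reduced form of $X'$ is $\omega_{\Sigma'}+\frac12d(\rho+|\zeta|^2)\wedge d\arg\zeta$, and it is non-degenerate. Hence, for fixed $w$, $t$ and $\arg\zeta$, the function $\frac12|z'|^2=\rho+|\zeta|^2$ increases strictly with $|\zeta|$, starting from $|t|$. So $\Psi$ is injective and its image contains a neighbourhood of $K'$. By local compactness it is a homeomorphism near $K'$. The composite of the three steps is the required chart.
\end{proof}

\subsection{Example of a Lagrangian fibration of type $(2,1)$}\label{sec flat}

We now have a smooth symplectic manifold $X$, but $f_0$ is only continuous along $K$. Composing $f_0$ with a very flat homeomorphism of the base would make it smooth, at the price of making the whole central fibre critical. We compensate by crowding the fibres together over $U$.

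\begin{proof}[Proof of Theorem \ref{exist}]
Translate $q$ so that $U$ is the square $(-\frac12,\frac12)^2$. Choose a positive continuous function $\ell$ on $U$, tending to $0$ at $\partial U$, with $\{|p|\le\ell(q)\}\subset W$. We shall change the fibres only in
\[
\mathcal W=\{(q,p,t,\psi): q\in U,\ |(p,t)|<\ell(q)\}\subset X .
\]

\emph{Step 1: a slow contraction of $U$.} Let $\chi_0$ be a radial cut-off function, equal to $1$ for $|q|\le\frac18$ and to $0$ for $|q|\ge\frac14$. Fix $c>0$ with $4c<\frac18$ and $c|d\chi_0|\le\frac14$, and put $V^0=c\chi_0\,q/|q|$. Choose fields $V^k=\beta_kq$, with $\beta_k\ge0$ compactly supported in $U\cap\{|q|>4c\}$. We ask that the sets $\{\beta_k>0\}$ cover $U\cap\{|q|\ge\frac18\}$ and that $\sum\|DV^k\|\le\frac14$.

Start from $V^0$ and switch on each $V^k$ at a sufficiently late time. This gives a smooth family of outward radial fields $V_s$, $s\ge0$, on $U\setminus0$. Their supports $S_s$ are compact in $U$ and increase to $U$. For a small constant $r_1>0$ they satisfy
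\begin{equation}\label{slow}
\langle DV_s\,v,v\rangle\ge-\tfrac12|v|^2,\qquad \ell>r_1e^{2-s}\ \text{ on } S_s .
\end{equation}
Let $\Theta^o(q,s)$ be the flow of $-V_s$. Each $q\ne0$ moves along its ray and reaches $0$ at a finite time $R(q)$. The map $\mathbf R(q)=R(q)q/|q|$ is a diffeomorphism $U\to\R^2$, equal to $q/c$ near $0$. We have $\Theta^o(q,s)=c(R-s)q/|q|$ whenever $0<R-s\le4$.

\emph{Step 2: a fast contraction at the centre.} Let $m$ be a smooth non-decreasing function with $m(u)=e^u$ for $u\le-1$ and $m(u)=1$ for $u\ge0$. Let $N$ be a smooth non-decreasing function on $[0,\infty)$, zero near $0$, with $N'\ge1$ on $[1,\infty)$. It will be chosen in Step 4. For $\nu\in\R$ put
\[
P(R,\nu)=\int_0^Rm\big(N(R')-\nu\big)\,dR',\qquad s(\nu)=\int_0^\infty\Big(1-m\big(N(R')-\nu\big)\Big)dR' .
\]
Then $s'\ge0$, $s=0$ for $\nu\le0$, and $s\to\infty$ as $\nu\to\infty$. Let $R_\nu$ be the first point at which $N\ge\nu$. For $R\ge R_\nu$ we have $P=R-s(\nu)$. Since $0\le P(R_\nu,\nu)\le1+\int_{-\infty}^0m<3$, it follows that
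\begin{equation}\label{front}
s(\nu)\le R_\nu<s(\nu)+3 .
\end{equation}
We may therefore define a smooth family of diffeomorphisms of $U$ by
\[
\Theta(q,\nu)=\begin{cases} c\,P(R(q),\nu)\,q/|q| & \text{if } R(q)<s(\nu)+4,\\ \Theta^o(q,s(\nu)) & \text{if } R(q)>s(\nu)+3.\end{cases}
\]
It is the identity for $\nu\le0$, and it is always the identity outside $S_{s(\nu)}$.

Write $\partial_\nu\Theta=-\mathcal V_\nu\circ\Theta$. In the second region $\mathcal V_\nu=s'V_s$. In the first, $\mathcal V_\nu$ is radial and rotation invariant, and $D\mathcal V_\nu$ is symmetric with eigenvalues $-P_{R\nu}/P_R\ge0$ and $-P_\nu/P\ge0$. So everywhere
\begin{equation}\label{mono}
\langle D\mathcal V_\nu\,v,v\rangle\ge-\tfrac12s'(\nu)|v|^2 .
\end{equation}

\emph{Step 3: the new fibration.} The function $r(\nu)=r_1\exp(e^{-\nu}-s(\nu))$ is a decreasing diffeomorphism $\R\to(0,\infty)$. For $(A,t)\in\R^2\times\R$, $(A,t)\neq0$, define $\nu$ by $r(\nu)=|(A,t)|$. Let $M=D_q\Theta(q,\nu)$ and put
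\[
J(q,A,t,\psi)=(q,\,M^TA,\,t,\,\psi)\quad\text{on }\mathcal W .
\]
Let $J$ be the identity on the central fibre and outside $\mathcal W$. By (\ref{slow}), $M$ is the identity wherever $|(A,t)|$ is close to or larger than $\ell(q)$. Hence $J$ is smooth off the central fibre.

To invert $J$ at $(q,p,t)$ with $(p,t)\ne0$, we must solve
\begin{equation}\label{implicit}
G:=\log\big|\big(M(q,\nu)^{-T}p,\,t\big)\big|-\log r(\nu)=0
\end{equation}
for $\nu$. We have $\partial_\nu M^{-T}=(D\mathcal V_\nu)^TM^{-T}$. So (\ref{mono}) gives
\begin{equation}\label{Gnu}
\partial_\nu G\ge\tfrac12s'(\nu)+e^{-\nu}.
\end{equation}
Thus $G$ increases from $-\infty$ to $+\infty$, and the solution is unique and smooth. Therefore $J$ is a diffeomorphism off the central fibre, and it preserves $\mathcal W$.

The solution $\nu$ tends to $\infty$ exactly when $(p,t)\to0$, locally uniformly in $q$. So $J$ and $J^{-1}$ are continuous along $U\times S^1$. They are continuous along $K$ because they preserve $q$ and $\mathcal W$, and $\ell\to0$ at $\partial U$. Hence $J$ is a homeomorphism of $X$.

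The map $\varphi(A,t)=(e^{-\nu}A,t)$ extends to a homeomorphism of $\R^3$ which fixes $0$ and is a diffeomorphism elsewhere. Define
\[
f=\varphi\circ f_0\circ J^{-1},
\]
and restrict it to the preimage of a small ball. By construction $f$ is conjugate to $f_0$, and $f_3=\mu$. In $\mathcal W$, a fibre of $f$ is the product of a circle orbit with the graph of $d_q\langle A,\Theta(q,\nu)\rangle$, where $A$, $t$ and $\nu$ are constant. So it is Lagrangian. Near $\Sigma\setminus K$ we have $f=\varphi\circ f_0$, so the critical points there keep their type.

Where $N(R(q))\le\nu-1$ we have $\Theta=e^{-\nu}\Theta_0(q)$. Here
\[
\Theta_0(q)=c\,\frac q{|q|}\int_0^{R(q)}e^{N(R')}dR'
\]
is a diffeomorphism $U\to\R^2$ which does not depend on $\nu$. In that region
\begin{equation}\label{inner}
f=\big(D\Theta_0(q)^{-T}p,\ t\big).
\end{equation}
The region contains a neighbourhood of $U\times S^1$, so $f$ is a smooth submersion there. The set $\{q=0,\ \psi=0\}$ is a Lagrangian section.

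\emph{Step 4: flatness along $K$.} Fix finitely many charts of $X$ covering the central fibre. Let $Q_s$ be the union of $\{r_1e^{-s}\le|f_0|\le er_1\}$ and the part of $\overline{\mathcal W}$ over $S_s$. This is a compact subset of $X\setminus K$. Let $D_k(s)\ge e^s$ bound the derivatives of order at most $k$ of the following maps:
\begin{itemize}
\item $(q,f_0)$ on $Q_s$;
\item $\mathbf R$ on $S_s$, and its inverse on $\mathbf R(S_s)$;
\item $\Theta^o(q,s')$ and $(D_q\Theta^o)^{-1}$, for $s'\le s$ and $R(q)\ge s'+3$.
\end{itemize}
These bounds do not depend on $N$, and we may take them increasing in $s$. We choose $N$ so that, for every $k$,
\begin{equation}\label{N}
N(s)\ge D_k(s)\ \text{ for large } s,\qquad N^{(k)}=O(N^{C_k}).
\end{equation}
To do this, let $N$ on $[2,\infty)$ be the inverse of
\[
\nu\mapsto2+\int_2^\nu\Big(u^{-2}+\sum_jb(u-\nu_j)\Big)du ,
\]
where $0\le b\le\frac12$ is a bump function of integral $1$. The derivative of this function lies between $\nu^{-2}$ and $1$, and its higher derivatives are bounded. This gives $N'\geq1$ and the second condition in (\ref{N}). The first holds if the $\nu_j$ are sparse enough.

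Call a function \emph{tame} if each of its derivatives is bounded by a power of $\nu$ as $\nu\to\infty$. By (\ref{front}) and (\ref{N}), $D_k(s(\nu))\le\nu$ for large $\nu$. So the maps listed above are tame when $s=s(\nu)$.

The functions $P$ and $s$ are tame by (\ref{N}), because $m(N-\nu)$ is constant for $R\ge R_\nu$ and $R_\nu\le\nu$. The interval on which $\nu-3\le N\le\nu-2$ has length at least $\nu^{-C}$, and $m=m'\ge e^{-3}$ on it. Hence, after enlarging $C$, we have $s'(\nu)\ge\nu^{-C}$, and
\[
P\ge\nu^{-C},\qquad P_R\ge e^{-2}\qquad\text{when } N(R)\ge\nu-2 .
\]
It follows that $M^{-1}$ is a tame function of $(q,\nu)$ on the set $N(R(q))\ge\nu-2$.

Let $x\notin K$ tend to $K$. Let $(A,t)=f_0(J^{-1}x)$, with parameter $\nu$; then $\nu\to\infty$, or $\nu=\infty$ on the central fibre. There are two cases.

Suppose first that $x\notin\mathcal W$, or that $N(R(q))\ge\nu-2$. Either $x$ lies in $\mathcal W$ over $S_{s(\nu)}$, or $|f_0(x)|=r(\nu)$. In both events $x\in Q_{s(\nu)}$. Since $1/r(\nu)\le e^{s(\nu)}/r_1$, the function $G$ of (\ref{implicit}) is tame in $(x,\nu)$ at the solution; outside $\mathcal W$ we take $M$ to be the identity. By (\ref{Gnu}), $\partial_\nu G\ge\frac12\nu^{-C}$. So $\nu$ and $A$ are tame functions of $x$. Every derivative of $(f_1,f_2)=e^{-\nu}A$ is then bounded by $e^{-\nu}$ times a power of $\nu$.

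Otherwise (\ref{inner}) holds near $x$. Fix the number $\nu_0=N(R(q))+\frac32$, which tends to $\infty$ as $x\to K$. Near $x$ we have $(f_1,f_2)=e^{-\nu_0}M(q,\nu_0)^{-T}p$, and $x\in Q_{s(\nu_0)}$ by (\ref{front}). So every derivative is bounded by $e^{-\nu_0}$ times a power of $\nu_0$.

Thus $f_1$, $f_2$ and all their derivatives tend to zero at $K$. These functions are therefore smooth on $X$ and flat along $K$. We conclude that $f$ is $C^\infty$ with $\Crit f=\Sigma$.
\end{proof}

\section{The invariants}\label{sec inv}

\subsection{The affine structure}

Let $\Gamma\subset\R^2$ consist of three arcs issuing from $0$, in anticlockwise order, disjoint and smooth away from $0$. We call $\Gamma$ \emph{admissible} if the functions $I_1$, $I_2$ and $-I_1-I_2$ have positive derivative along the first, second and third arc respectively. Give the chambers between arcs $1,2$, arcs $2,3$ and arcs $3,1$ the vectors $n=(0,0)$, $(1,0)$ and $(0,1)$.

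Let $B_\Gamma$ be $\R^2\times\R$ with discriminant $\Gamma\times\{0\}$ and the following affine charts. Where $\hat t\ne0$ we use $(I,\hat t)$. Across each chamber we use $(I-\max(\hat t,0)\,n,\ \hat t)$. The usual straight negative vertex (see \cite[\S2]{CBM2}) is of this form, with arcs in the directions $(2,-1)$, $(-1,2)$ and $(-1,-1)$.

\begin{prop}\label{affine}
For $\lambda$ small, the actions of $\mathcal F$ identify a neighbourhood of the vertex with a neighbourhood of $0$ in $B_\Gamma$, for an admissible $\Gamma$. Its first two arcs lie on either side of the ray through $(1,1)$ and are asymptotic to it. The third is asymptotic to the opposite ray.
\end{prop}

\begin{proof}
The fibres of $f$ differ from those of $f_0$ by exact forms, so we may compute with $f_0$. For $t\ne0$ a primitive of $\omega_t$ is $-p\cdot dq+\beta_t$, where
\[
\beta_t=\tfrac12(\rho-|t|)\,d\theta+\tfrac12(\rho_0-\rho)\alpha .
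\]
So on each half space the actions are $\hat t=2\pi t$ and $I_i=p_i-\oint\beta_t$, the integral being taken over the $i$-th coordinate circle. They extend continuously to $t=0$. The form $\beta_t$ is $O(\lambda)$ and vanishes on $W$. We may therefore assume $|I-p|\le\kappa(|p|)/10$.

Let $n$ be the vector of winding numbers of $F$ on the tori over a chamber. The formula for $\beta_t$ shows that $I-\max(\hat t,0)\,n$ is smooth across that chamber. Along $\Delta_1$ and $\Delta_2$, the functions $q_2+i(\eta+\kappa)$ and $q_1-i(\eta-\kappa)$ are positive. So $n$ jumps by $(0,1)$ and $(1,0)$ respectively as we leave the chamber between these arcs. An integral shear of the upper half space makes $n=0$ on that chamber.

For fixed $t$, the map $p\mapsto I$ is a local homeomorphism away from $p=0$. Near the legs this follows from Theorem \ref{edge}(i), since $\partial\mathcal A/\partial s_1\to\infty$. As $|I-p|<|p|$, the map is a covering of degree one over a punctured disc. Hence $(I,\hat t)$ is a homeomorphism near $0$.

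By Theorem \ref{edge}(i) again, the legs are smooth graphs over their monodromy invariant actions $I_1$, $I_2$ and $I_1+I_2$. The estimate on $|I-p|$ gives the signs and the positions of the arcs.
\end{proof}

\subsection{The fibrations $\mathcal F_H$}

We cut and reglue along a Hamiltonian flow, as is done for the other fibres in \cite{VN,CB}. The periods of $\mathcal F_H$ on $\{t>0\}$ will be $dI_1$, $d(I_2+H)$ and $d\hat t$. A \emph{marked} equivalence is one which matches these three forms. Every equivalence preserves the monodromy invariant period $d\hat t$ up to sign, and acts on the periods through $GL_3(\Z)$. So Theorem \ref{invariants} also gives invariants of unmarked germs, up to a countable ambiguity.

\begin{proof}[Proof of Theorem \ref{invariants}]
Let $\tilde X$ be the infinite cyclic cover of $X$ on which $q_2$ lifts to a continuous real function. Let $\mathsf T$ be the deck transformation, so that $q_2\circ\mathsf T=q_2+1$. Let $\Phi^s$ be the Hamiltonian flow of $H\circ f$ on $\tilde X$. It commutes with $\mathsf T$.

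On the central fibre, $\Phi^s$ fixes the preimage of $K$ and preserves each lift of $U\times S^1$. It therefore changes $q_2$ by at most $1$. After shrinking $B$ we may assume $|q_2\circ\Phi^4-q_2|\le2$. Put
\[
k=\frac14\int_0^4q_2\circ\Phi^s\,ds,\qquad \Psi(x)=\Phi^{k(x)}(x).
\]
Then $k\circ\mathsf T=k+1$, and the derivative of $k$ along the flow is at least $-\frac12$. So $\Psi$ is bijective on every flow line. By invariance of domain it is a homeomorphism of $\tilde X$. It preserves the fibres and the critical set, and $\Psi\circ\mathsf T=\mathsf T\circ\Phi^1\circ\Psi$.

Hence the symplectomorphism $\mathsf T\circ\Phi^1$ acts freely and properly. The quotient $\mathcal F_H$ is a smooth Lagrangian fibration conjugate to $\mathcal F$. With the appropriate sign convention for the flow, its second period is $d(I_2+H)$, and the other two are unchanged.

The critical circles over $\Delta_1$ lift to $\tilde X$. So the normal form coordinates along $\Delta_1$ are the same for every $H$, and passing from $\mathcal F$ to $\mathcal F_H$ adds $H$ to the function in Theorem \ref{edge}(i). Suppose a marked equivalence relates $\mathcal F_H$ and $\mathcal F_{H'}$, and normalise $H(0)=H'(0)=0$. The equivalence preserves each leg, since the legs have different monodromy. It matches the actions themselves, since they are continuous and vanish at the vertex. By Theorem \ref{edge}(iii), $H-H'$ is flat along $\Delta_1$.
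\end{proof}

\section{Limits on the regularity}

\begin{proof}[Proof of Theorem \ref{sharp}]
Let $(X,\omega,f)\in\mathcal L(2,1)$. The regular part of the central fibre is a single orbit $\mathcal O\cong\R^2\times S^1$. Its period extends to a closed period form $d\mu$ near $0$, with $d\mu(0)\ne0$. After shrinking $B$, the function $\mu\circ f$ generates a circle action on $X$. The action is analytic if $(X,\omega,f)$ is.

The orbits of this action are null-homotopic in $X$, because those in $\mathcal O$ are the collapsing circles. The action preserves the critical circles over the legs, and these have infinite order in $H_1(X,\Z)$. So it fixes them pointwise. The fixed set is therefore $\Sigma$, which is thus a smooth surface, and an analytic one in the analytic case.

Let $K_1,K_2$ be the two components of $K$ with its node removed. Number the legs so that the two sides of $K_j$ in $\Sigma$ map to $\Delta_j$ and $\Delta_3$.

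Suppose that $f$ is analytic. Take an analytic arc in $\Sigma$ crossing $K_j$ transversally at a general point. Its image under $f$ is the germ of $\Delta_j\cup\Delta_3$. The complexified images, for $j=1,2$, are irreducible curve germs which both contain $\Delta_3$. So they coincide. But an irreducible curve germ has at most two real half branches, and this one contains all three legs. This is a contradiction.

Return to the smooth case. The node is fixed by all the flows, so the flows preserve $K_1$ and $K_2$. Since $\Crit f$ is a surface, a non-degenerate critical point has no elliptic or hyperbolic component. It is thus of rank one and focus-focus type. In particular the node is degenerate.

Suppose that $x_1\in K_1$ and $x_2\in K_2$ are both non-degenerate. By the normal form at $x_j$, the set $\overline{\Delta_j\cup\Delta_3}$ is a smooth curve with tangent line $\operatorname{im}df_{x_j}$ at $0$. Both curves contain $\Delta_3$, so the two lines coincide. Choose a covector $\xi\in T_0^*B$ which annihilates this line and is not a multiple of $d\mu(0)$. Let $\Phi^s$ be its flow on the central fibre.

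In the normal form at $x_j$, this flow fixes $x_j$ and has a non-zero hyperbolic part. Hence there are points $y_j\in\mathcal O$ with $\Phi^s(y_j)\to x_j$ as $s\to+\infty$. Now $y_2=a\cdot y_1$ for some $a\in T_0^*B$, and the action of $a$ commutes with $\Phi^s$. So $x_2=a\cdot x_1\in K_1$, a contradiction.
\end{proof}

\section{Compact examples}

We use the main theorem of \cite{CBM}, in the form stated in \cite[\S2]{CBMS}. For $(B,\Delta)$ as in Theorem \ref{compact}, it provides a compact symplectic manifold with a piecewise smooth fibration over $B$ and a Lagrangian section avoiding the critical points. Outside small discs around the negative vertices, this fibration is smooth and induces the given affine structure. There it is of type $(1,2)$ at the positive vertices, and of the form in Theorem \ref{edge} along the edges.

\begin{proof}[Proof of Theorem \ref{compact}]
We keep the fibration of \cite{CBM} outside a ball around each of the discs, and replace it inside. In the ball, $B$ is a model $B_\Gamma$ with straight arcs.

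Take a much smaller disc about the vertex in the plane $\hat t=0$, and in it draw the graph of Proposition \ref{affine}. Prolong its arcs radially, rounding the corners. The triples of ray directions which form an admissible graph make up a convex set of angles. Turning the rays slowly, as a function of the logarithm of the radius, we therefore reach $\Gamma$ through an admissible graph $\Gamma'$. There is room for this if the inner disc is small enough. Replace $B_\Gamma$ by $B_{\Gamma'}$; the two agree near the boundary of the ball.

Near the vertex we have the fibration $\mathcal F$. It remains to fill in a compact segment of each leg. Along the leg, take as affine coordinates $\hat t$, the invariant action $r$, and a third action $\mathcal A$. The leg is then a smooth graph $\mathcal A=h(r)$ in the plane $\hat t=0$.

Near the two ends of the segment, the given fibrations determine functions $H^0$ and $H^1$ as in Theorem \ref{edge}(i). We use the symmetries of the normal form to arrange that $2\pi s_2=\hat t$ and that $\mathcal A$ increases with $s_1$. Then $H^i(0,r)=h(r)$. By a partition of unity in $r$, choose $H$ along the whole segment which agrees with $H^0$ and $H^1$ near the ends and satisfies $H(0,r)=h(r)$. Take the fibration given by Theorem \ref{edge}(ii). Since $\partial\mathcal A/\partial s_1>0$ near $s=0$, its actions identify a thin neighbourhood of the segment with a neighbourhood of the same segment in $B_{\Gamma'}$.

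Each piece has a Lagrangian section. Its part over the regular values is therefore canonically identified with an open subset of $T^*(B\setminus\Delta)/\Lambda$. Where two pieces overlap along $\Delta$, they have the same base coordinates and the same function $H$. By Theorem \ref{edge}(ii), the identification between them extends smoothly over the singular fibres. The pieces thus glue to a closed symplectic manifold $X$. Their bases define a smooth structure on $B$, for which $X\to B$ is a $C^\infty$ Lagrangian fibration with the stated fibres.
\end{proof}

\end{document}
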